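# THE CORONA THEOREM FAILS FOR SUBSETS OF TWO LIPSCHITZ GRAPHS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We construct a compact subset of the union of two Lipschitz graphs in whose complement the corona theorem fails. The complement is a regular domain of Parreau–Widom type.

For subsets of a line the corona theorem is due to Garnett and Jones. Moore extended it to subsets of a $C^{1+\alpha}$ curve, and NewDelman proved it for homogeneous subsets of a Lipschitz graph.

Our construction is quantitative. It shows that the corona constant of plane domains of connectivity $m$ is at least $\exp\big((\log^* m)^c\big)$.

## CONTENTS

1. Introduction
2. The main result
3. Idea of the proof
4. Some auxiliary results
5. Joining two blocks
6. The main lemma
7. The Fermat curve and its annular covers
8. The main construction
9. The lower bound for solutions

## Notation

| | |
|---|---|
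| $\widehat{\mathbb C}$, $\mathbb D$ | the Riemann sphere and the open unit disc; |
| $D(a,r)$ | the open disc with center $a$ and radius $r$; |
| $H^\infty(\Omega)$ | the bounded analytic functions on $\Omega$; |
| $\lvert F\rvert$ | $\max(\lvert F_1\rvert,\lvert F_2\rvert)$, for $F=(F_1,F_2)\in\mathbb C^2$; |
| $F\cdot g$ | $F_1g_1+F_2g_2$; |
| $\log^* m$ | the number of times $\log$ must be applied to $m$ to reach a value at most $1$; |
| $C$, $c$ | positive absolute constants, which may change from line to line. |

If $u$ is analytic off a compact set $E$, then "$|u|\ge\eta$ at $E$" means $\liminf_{z\to E}|u(z)|\ge\eta$. An inequality on a set is asserted at those points of the set where its terms are defined.

# 1. Introduction

We show that the corona theorem can fail in a plane domain whose boundary lies on two Lipschitz graphs. We begin with the definitions and the known results.

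Functions $f_1,\dots,f_n\in H^\infty(\Omega)$ are *corona data* if $\delta\le\max_i|f_i|\le1$ on $\Omega$ for some $\delta>0$. The *corona theorem holds* in $\Omega$ if for all such data the equation $\sum f_ig_i=1$ has a solution with $g_i\in H^\infty(\Omega)$. Carleson [3] proved this for the disc. Cole found a Riemann surface where it fails, see [7, Chapter 4]. Other such surfaces were found by Barrett and Diller [1], and by Nakai [12], whose example is of Parreau–Widom type. Recently Pan, Wang and Yu [14] gave counterexamples in the ball and the polydisc of $\mathbb C^n$, $n\ge2$.

For infinitely connected plane domains, the published results known to us are all positive. Behrens [2] treated domains with small, well separated holes. Jones and Marshall [10] gave a criterion in terms of the critical points of Green's function, and Handy [9] treated certain square Cantor sets.

Another line of work assumes that the boundary lies on a good curve. Carleson [4] proved the theorem in the complement of a homogeneous subset of $\mathbb R$, that is, a subset with uniformly positive density of length. Garnett and Jones [8] removed the homogeneity assumption. Moore [11] replaced the line by a $C^{1+\alpha}$ curve, see also [5]. NewDelman [13] proved the theorem for homogeneous subsets of a Lipschitz graph.

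**1.1. The corona constants.** Let $\mathcal C(m,\delta)$ be the least number with the following property: in every domain with at most $m$ complementary components, every pair with $\delta\le\max(|f_1|,|f_2|)\le1$ has a solution bounded by $\mathcal C(m,\delta)$. Gamelin [6] showed that these constants are finite. He also showed that the corona problem for plane domains amounts to asking whether they, and their analogues for more functions, stay bounded as $m\to\infty$. We give an explicit unbounded lower estimate.

# 2. The main result

Let $\Omega$ be regular for the Dirichlet problem, with Green's function $G$. It is of *Parreau–Widom type* if the first Betti number of $\{G>\alpha\}$ is an integrable function of $\alpha\in(0,\infty)$, see [15].

**Theorem 2.1.** *Let $0<\delta<1$. There are functions $A_1,A_2:\mathbb R\to\mathbb R$, Lipschitz with an absolute constant, and a compact set*
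$$E\subset\{x+iA_1(x):x\in\mathbb R\}\cup\{A_2(y)+iy:y\in\mathbb R\}$$
*with the following properties. The set $\Omega=\widehat{\mathbb C}\setminus E$ is a regular domain of Parreau–Widom type. There are $f_1,f_2\in H^\infty(\Omega)$ with $\delta\le\max(|f_1|,|f_2|)\le1$ such that $f_1g_1+f_2g_2=1$ has no solution in $H^\infty(\Omega)$.*

**Theorem 2.2.** *There is an absolute constant $c>0$ such that, for $0<\delta<1$ and $m\ge m_0(\delta)$,*
$$\mathcal C(m,\delta)\ge\exp\big((\log^*m)^c\big).$$
*This bound already holds for complements of at most $m$ parallel segments lying on two Lipschitz graphs with an absolute Lipschitz constant.*

*Remark 2.3.* The construction places slits along nested closed curves, so it says nothing about subsets of a single graph. We do not optimize $c$, and we prove no upper bound for $\mathcal C(m,\delta)$.

The final obstruction in the proof is a version of Cole's example, and Lemma 7.2 is his averaging argument. Two further ideas occur in [14], in several variables. One is to force common Taylor coefficients one at a time, by division and the maximum principle. The other is to use these coefficients to make a solution invariant under the deck transformations of Cole's surface [14, Proposition 2.4]. The passage from finite to infinite connectivity by small copies goes back to [2, 6]. The new part is the mechanism which forces divisibility in the plane, developed in Sections 5 and 6.

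# 3. Idea of the proof

Let $\kappa\in(0,1/20)$ be the absolute constant of Lemma 4.1 below. A set is *admissible* if it is a finite union of disjoint closed segments parallel to $e^{i\pi/4}$, and the segments can be divided into two families such that
$$|\operatorname{Re}(z-z')|\ge\kappa|z-z'|\ \text{ on the first},\qquad |\operatorname{Im}(z-z')|\ge\kappa|z-z'|\ \text{ on the second}.\tag{3.1}$$
Real Lipschitz functions extend to $\mathbb R$ with the same constant. So any set satisfying (3.1) lies on two graphs as in Theorem 2.1, with Lipschitz constant $1/\kappa$. Both main theorems reduce to the following one.

**Theorem 3.1.** *There is an absolute constant $C_0$ with the following property. Let $1/2<\theta<1$. For every large $N$ there are an admissible set $E\subset D(0,2)$ with $m$ segments, $\log^*m\le N^{C_0}$, and $F\in H^\infty(\widehat{\mathbb C}\setminus E)^2$ with $F(\infty)=(1,0)$, such that:*

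1. *$1-o(1)\le|F|\le\theta^{-1}+o(1)$, uniformly as $N\to\infty$;*
2. *if $g=(g_1,g_2)$ is analytic in $D(0,4)\setminus E$ and $|F\cdot g-1|\le1/2$ there, then $\sup|g|\ge\theta^{-N/3}$.*

Here is the plan. Suppose that $u$ is bounded and analytic off $E$ and vanishes only at $\infty$, to order $q$. We put small copies of $E$ at the vertices of a long tree. The children of a vertex are placed so that any Laurent term of order less than $q$ at the vertex raises the real part of a function at some child. A bounded function $g$ cannot keep rising. So near some copy those terms are negligible, and there $(g-\mathrm{const})/u$ is bounded.

To repeat this step, we need one function, vanishing only at $\infty$, which is close to $u$ near every copy. We obtain it by surrounding the copies with closed walls of short slits. The walls have so little length that they do not disturb the tree argument, and two Lipschitz graphs can carry all of them.

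After $j$ repetitions, every bounded function has almost the same $j$-jet at all members of some group of innermost holes. We make these holes into annular covers of a Fermat curve. A bounded solution then almost descends to the curve, where Cole's argument applies.

**3.1. Theorem 3.1 implies the main theorems.** Fix $\delta<\theta'<\theta<1$ with $\theta>1/2$. For Theorem 2.2, take the largest $N$ with $N^{C_0}<\log^*m$ and the data $\theta'F$. Any $c<1/C_0$ will do.

For Theorem 2.1, let $E_k,F_k,m_k$ correspond to an increasing sequence of large values of $N$. Put $\sigma=e^{i\pi/4}$ and $\varepsilon_k=2^{-k}\varepsilon$, with $\varepsilon$ small. Choose $0<a_k<1$ with $a_{k+1}\le a_k/4$ and $\sum m_k\sqrt{a_k}<\infty$. Let $z_k=(z-a_k\sigma)/(\varepsilon_ka_k)$, and define
$$E=[-\sigma,0]\cup\bigcup_k\{z:z_k\in E_k\},\qquad F(z)=(1,0)+\sum_k\frac z{a_k\sigma}\big(F_k(z_k)-(1,0)\big).$$
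Chords joining different pieces of $E$ are almost parallel to $\sigma$, so (3.1) holds. The complement $\Omega$ is connected. It is regular, since every boundary point lies on a segment of $E$.

By the Schwarz lemma, $|F_k(z_k)-(1,0)|\le C/(1+|z_k|)$. The discs $D(a_k\sigma,a_k/2)$ are disjoint. Outside the $k$th disc, the $k$th term of the series is $O(\varepsilon_k\min(1,|z|/a_k))$. Inside it, the term differs from $F_k(z_k)-(1,0)$ by $O(\varepsilon_k)$. Hence $\delta\le|\theta'F|\le1$, and
$$\sup_{|z_k|<4}|F(z)-F_k(z_k)|\to0\qquad(k\to\infty).$$
A bounded solution of $F\cdot g=1$ would therefore contradict statement 2 for large $k$.

Comparison with the complement of $[-\sigma,0]$ gives $G(z,\infty)\le C|z|^{1/2}$. Extend $G$ by zero to $E$. Every component of $\{G\le\alpha\}$ meets $E$, and one component contains both $[-\sigma,0]$ and $D(0,c\alpha^2)$. So the Betti number of $\{G>\alpha\}$ is at most the sum of the $m_k$ with $C\sqrt{a_k}\ge\alpha$. This is integrable in $\alpha$. $\square$

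# 4. Some auxiliary results

The walls will have the shape of a slightly twisted oval.

**Lemma 4.1.** *There are small constants $\epsilon_0,\beta,\kappa>0$ with the following property. Let $p(\zeta)=\zeta^4+i\epsilon_0$, and let a closed curve $\zeta=R(\phi)e^{i\phi}$ be sufficiently $C^1$-close to $\{|p|=1\}$. Let $A$ be the part of the curve where $\phi\in[-\beta,\pi/2-\beta]$ modulo $\pi$, and let $A'$ be the rest. Then*
$$|\operatorname{Re}(\zeta-\zeta')|\ge2\kappa|\zeta-\zeta'|\ \text{ on }A\cup\{0\},\qquad|\operatorname{Im}(\zeta-\zeta')|\ge2\kappa|\zeta-\zeta'|\ \text{ on }A'\cup\{0\}.$$

*Proof.* The curve $\{|p|=1\}$ has the equation $R^8+2\epsilon_0R^4\sin4\phi+\epsilon_0^2=1$. For small $\epsilon_0$ it is $C^2$-close to the unit circle, and $R'(0)<0$. So $x(\phi)=R(\phi)\cos\phi$ has exactly two critical points, $\phi_0$ and $\phi_0+\pi$, where $\phi_0$ is small and negative.

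Take $0<\beta<|\phi_0|$. On $[-\beta,\pi/2-\beta]$ we have $x>0$ and $x'<0$. The opposite signs hold on the opposite arc. This gives the first inequality for some $\kappa$, and it persists under small $C^1$ perturbations. The second follows because $\{|p|=1\}$ is invariant under multiplication by $i$. $\square$

We may assume $\epsilon_0<4^{-4}$ and $\kappa<1/20$. Call $\omega$ *oblique* if $|\omega|=1$ and $|\operatorname{Re}\omega|,|\operatorname{Im}\omega|\ge1/10$.

**Lemma 4.2.** *Let $0<t<1/9$ and $q\ge1$. There are $n\le Cq^2$ points $\sigma_k=t^k\omega_k$, $0\le k<n$, with $\omega_k$ oblique, such that for all complex $\mu_l$*
$$\max_k\ \operatorname{Re}\sum_{l=1}^q\mu_l\sigma_k^{-l}\ \ge\ \tfrac14\max_l|\mu_l|.$$

*Proof.* Take a prime $P\in(100q,200q]$ and put $n=q(P+2)$. Let $\omega_k$ run periodically through the oblique $P$th roots of unity.

The largest $l$ maximizing $|\mu_l|t^{-lk}$ is nondecreasing in $k$. So it takes one value $l$ at $P+2$ consecutive indices. Let $k$ be one of the middle $P$ indices. Comparison at $k\pm1$ shows that term number $l'$ is at most $t^{|l'-l|}$ times term number $l$ in modulus. Thus the other terms add up to at most a quarter of term number $l$.

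The map $\omega\mapsto\omega^{-l}$ permutes the $P$th roots of unity. Hence at least $P/3-1$ roots satisfy $\operatorname{Re}(\mu_l\omega^{-l})\ge|\mu_l|/2$. At most $0.13P+4$ roots are not oblique. So one of these roots is oblique, and it occurs among our $P$ indices. $\square$

Let $X$ be a finite union of disjoint segments. Let $g$ be analytic, with $|g|\le1$, in a neighborhood of $X$ with $X$ removed. The *Cauchy part* $g_X$ is the unique function analytic off $X$, vanishing at $\infty$, such that $g-g_X$ extends analytically across $X$. It is additive in $X$.

**Lemma 4.3.** *We have $|g_X(z)|\le\operatorname{length}(X)/\operatorname{dist}(z,X)$. If $X\subset D(a,2\tau)$, and $g$ is analytic with $|g|\le1$ in $D(a,4\tau)\setminus X$, then $|g_X|\le5$.*

*Proof.* For the first bound, shrink the contour of the Cauchy integral to $X$. For the second, Cauchy's formula gives $|g-g_X|\le4$ in $D(a,3\tau)$, and the maximum principle finishes the proof. $\square$

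# 5. Joining two blocks

A *block* is a pair $(E,u)$, where $E$ is admissible and $u\in H^\infty(\widehat{\mathbb C}\setminus E)$ vanishes at $\infty$ and nowhere else. It has *size at most $\Lambda$* if $E\subset D(0,2)$, the set $E$ has at most $\Lambda$ segments, and
$$(2+|z|)^{-\Lambda}\le|u(z)|\le\Lambda,\qquad z\in\mathbb C\setminus E.$$
In that case the zero of $u$ at $\infty$ has order at most $\Lambda$.

A *copy with ratio $\tau>0$* is the block $\big(a+\tau E,\ u((z-a)/\tau)\big)$. Its *frame* is $D(a,4\tau)$. If $|a|\le1$ and $\tau\le1/2$, the copy has size at most $C\Lambda\log(1/\tau)$.

**Lemma 5.1.** *There are absolute constants $r,t,C$, with $0<4t<r<1/200$, such that the following holds. Let $0<\eta,\varepsilon<1$ and $\Lambda\ge1/\eta$. Let $a_0=0$, let $a_1=\sigma$ be oblique, and put $D_i=D(a_i,r/2)$. For $i=0,1$ let $(E_i,u_i)$ be a block of size at most $\Lambda$ with*
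$$E_i\subset D(a_i,2t),\qquad|u_i|\le d\le\eta/C\ \text{ outside }D_i.$$
*Then there is a block $(E_0\cup E_1\cup W,\,u)$ of size at most $C(\Lambda+1/\varepsilon)$ such that:*

1. *the wall $W$ lies in the annuli $r/2<|z-a_i|<2r$, its length is at most $Cd/\eta$, and $|u|\ge\eta$ at $W$;*
2. *$|u/u_i-1|\le\varepsilon$ in $D_i$;*
3. *$|u|\le4\eta$ outside $D_0\cup D_1$, and $|u|\le\varepsilon$ outside $D(0,2)$.*

*Proof.* We fix $r$ small, and then $t$ small compared with $r$.

*Step 1. A meromorphic function.* Put $x=z/\sigma$ and
$$\chi(z)=\sum_{l<\mu}\binom{2\mu-1}{l}x^l(1-x)^{2\mu-1-l}.$$
Then $|1-\chi|\le2^{-\mu}$ in $D(0,3r)$ and $|\chi|\le2^{-\mu}$ in $D(\sigma,3r)$. Let the integer $\mu$ be a large multiple of $\Lambda+1/\varepsilon$, and put $G=\chi/u_0+(1-\chi)/u_1$. Then
$$|Gu_i-1|\le\varepsilon/10\ \text{ in }D(a_i,3r),\qquad|G|\le2(2+|z|)^{4\mu+\Lambda}\ \text{ everywhere}.\tag{5.1}$$
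With $p$ from Lemma 4.1, let
$$h(z)=\frac{p(z/r)\,p((z-\sigma)/r)}{p(\sigma/r)}.$$
In either coordinate $\zeta=(z-a_i)/r$ we have $h=p(\zeta)(1+O(r))$ for $|\zeta|\le3$. So $|h|\le1/2$ in $D_i$, and $|h|\ge15$ on the circles $|\zeta|=2$. Outside these circles $h$ has no zeros. The minimum principle and the growth of $h$ give $|h|\ge2+|z|$ there.

Let the integer $\nu$ be a large multiple of $\mu$, and put $H=G-h^\nu$. By (5.1),
$$|Hu_i-1|\le\varepsilon/5\ \text{ in }D_i,\qquad\tfrac12\le|H/h^\nu|\le2\ \text{ outside both discs }D(a_i,2r).\tag{5.2}$$

*Step 2. The poles of $1/H$.* In the annulus $1/2\le|\zeta|\le2$, write $H=G(1-\psi)$ with $\psi=h^\nu/G$. Here $|G|\ge1/(2d)$. In the larger annulus $1/3<|\zeta|<3$ we have $\big|\log|G|\big|\le C\Lambda$. So the harmonic function $\nu^{-1}\log|\psi|$ is as close as we wish to $\log|p|$, together with its first two derivatives on the smaller annulus.

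It follows that $\{|\psi|=1\}$ is a curve to which Lemma 4.1 applies. Along it, $\arg\psi$ is monotone with speed comparable to $\nu$. The zeros $b$ of $H$ are the points of this curve where $\psi=1$. They are simple, there are at most $C\nu$ of them, and consecutive ones are at distance comparable to $1/\nu$. Also
$$|1-\psi(z)|\ge c\min\big(1,\ \nu\operatorname{dist}(z,\{b\})\big).\tag{5.3}$$
Indeed, $\big|\log|\psi|\big|$ is comparable to $\nu$ times the distance from the curve, and near the curve $\log\psi$ is almost linear at scale $1/\nu$. Finally, for $|z-b|\le c/\nu$,
$$\frac1{H(z)}=\frac{\alpha_b}{z-b}\big(1+O(\nu|z-b|)\big),\qquad0<|\alpha_b|\le Cd/\nu.\tag{5.4}$$

*Step 3. Replacing poles by slits.* Let $J(x)=x-\sqrt{x^2-1}$ map $\widehat{\mathbb C}\setminus[-1,1]$ onto $\mathbb D$. Then $2xJ(x)=1+O(x^{-2})$ at $\infty$. Put
$$\ell_b=\frac{|\alpha_b|}\eta,\qquad x_b=\frac{z-b}{e^{i\pi/4}\ell_b},\qquad W=\bigcup_b\{z:x_b\in[-1,1]\},\qquad u=\frac1H\prod_b2x_bJ(x_b).$$
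Since $\ell_b\le Cd/(\eta\nu)$, the slits are much shorter than their mutual distances. Their total length is at most $Cd/\eta$. The function $u$ is analytic off $E_0\cup E_1\cup W$ and vanishes only at $\infty$.

Fix a small $c_1>0$. The sum of $|x_b|^{-2}$ over all $b$ with $|z-b|\ge c_1/\nu$ is at most $C(d/\eta)^2$. Outside the two annuli it is at most $C/\nu$. With (5.2), this gives statement 2, and $|u|\le\min(\varepsilon,\eta)$ outside the discs $D(a_i,2r)$.

In $D(b,c_1/\nu)$, formula (5.4) shows that $|u|$ is within a factor $2$ of $2\eta|J(x_b)|$. In the rest of the annuli, (5.3) gives $|u|\le Cd\le\eta$. This proves statements 1 and 3. The size is at most $C\nu$, by (5.2) and the maximum principle for $1/u$ in the discs $D(a_i,2r)$.

*Step 4. Admissibility.* Keep the families in $E_0$ and $E_1$. Put a new slit in the first family if its midpoint lies in the part $A$ of its curve, and in the second family otherwise. There are three new kinds of pairs to check.

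- For points on different slits of one curve, (3.1) follows from Lemma 4.1, since the slits are short compared with their distance.
- For a point of $E_i$ and a point of the wall around it, (3.1) follows from Lemma 4.1 with $\zeta'=0$, since $t/r$ is small.
- A point near $\sigma$ and a point near $0$ have a difference within $4r$ of the oblique vector $\sigma$. $\square$

**5.1. Stars.** Let $\sigma_k=t^k\omega_k$, $0\le k<n$, with $\omega_k$ oblique, and put $s=t^n$. Suppose we have a *central* block in $D(0,s)$ and a *satellite* block in each $D(\sigma_k,s)$. Suppose the function of each block is at most $d$ in modulus outside the concentric disc of radius $2s$. Let $0<\lambda\le d\le\eta/C$.

For $k=n-1,\dots,0$ in turn, join the block obtained so far to the $k$th satellite. To do so, apply Lemma 5.1 in the variable $z/t^k$, with $\varepsilon=\lambda$. Statement 3 and the inequality $4t<r$ supply the hypotheses for the next step. We call the result a *star*.

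Its walls have total length at most $Cd/\eta$, and they stay at distance at least $2s$ from $0$ and from every $\sigma_k$. Each joining changes the function by a relative error at most $\lambda$ on the discs of radius $2s$ involved and near all earlier walls.

Suppose the constituents are copies, with ratio at least $\lambda$, of blocks of size at most $\Lambda'$, where $\Lambda'\ge1/\eta$. Then the size of the star is at most
$$C^n\Lambda'/\lambda.\tag{5.5}$$

# 6. The main lemma

**Lemma 6.1.** *Let $0<\eta,\varepsilon<1/2$ and $\Lambda\ge\max(10,1/\eta,1/\varepsilon)$. Let $(E,u)$ be a block of size at most $\Lambda$, with $|u|\ge\eta/2$ at $E$. Put $u^*=\max_{|z|\ge4}|u|$.*

*There is a block $(E^+,u^+)$ of size at most $\exp\exp(C\Lambda^4)$, and there are copies $(E_v,u_v)$ of $(E,u)$ with disjoint frames $U_v\subset D(0,2)$ and $E^+\cap U_v=E_v$, such that the following holds.*

1. *In $U_v$ we have $|u^+/u_v-1|\le\varepsilon$. Outside the frames $|u^+|\le(1+\varepsilon)\max(u^*,4\eta)$, and $|u^+|\ge(1-\varepsilon)\eta$ at the segments lying there.*
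2. *For each $z\notin E^+$ there is an index $v_0$ with $\sum_{v\ne v_0}|u_v(z)|\le\varepsilon$. If $z$ lies in a frame, that frame is $U_{v_0}$.*
3. *If $g$ is analytic and $|g|\le1$ in $D(0,4)\setminus E^+$, then there are an index $v$ and a constant $a$, $|a|\le6$, such that*
$$|g-a|\le\frac C\eta\,|u_v|\quad\text{in }U_v\setminus E_v.$$

*Proof.* Let $q\le\Lambda$ be the order of the zero of $u$ at $\infty$. Take the points $\sigma_k$ of Lemma 4.2, and put $s=t^n$. Let $B=\exp(C_1\Lambda^3)$. The absolute constant $C_1$ is taken so large that $B$ exceeds $100\cdot20^\Lambda$ and every quantity $Cn\Lambda^2s^{-q-1}$ arising below. Put
$$\rho=B^{-3},\qquad\lambda=\rho^q,\qquad d=2\Lambda s^{-q}\lambda,\qquad T=\lceil B\rho^{1-q}\rceil.$$
Then $\lambda\le d\le\eta/C$, and
$$TB\lambda\le2/B\le\varepsilon/4.\tag{6.1}$$

Let $\mathcal T_0=(E,u)$. Let $\mathcal T_{i+1}$ be the star whose central block is a copy of $(E,u)$ with ratio $\rho$, and whose satellites are copies of $\mathcal T_i$ with ratio $\lambda$. Inductively, by (6.1), the function of $\mathcal T_i$ is bounded by $2\Lambda$ for $i\le T$. So the Schwarz lemma gives the bound $d$ required in Section 5.1.

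Put $(E^+,u^+)=\mathcal T_T$, and let $(E_v,u_v)$ be all the copies of $(E,u)$ used in it. By (5.5), its size is at most $(C^n/\lambda)^T\Lambda\le\exp\exp(C\Lambda^4)$.

*Proof of 1.* Each copy and each wall takes part in at most $nT$ joinings, and $nT\lambda\le\varepsilon/4$. This gives the assertions in the frames and at the walls.

For a point outside the frames, follow the joinings from the last one inward. Either the point falls outside $D_0\cup D_1$ at some joining, where the function is at most $4\eta$. Or we reach a copy of $(E,u)$, whose function at the point is at most $u^*$. The accumulated factor is at most $1+\varepsilon$.

*Proof of 2.* We prove the assertion for $\mathcal T_i$, with $iB\lambda$ in place of $\varepsilon$. It is trivial for $i=0$. If it holds for $i$, the sum of $|u_v|$ over the $k$th satellite of $\mathcal T_{i+1}$ is everywhere at most $\Lambda+1$. Apply the maximum principle to the subharmonic function $\sum|(z-\sigma_k)u_v|$. It shows that this sum is at most $2(\Lambda+1)\lambda/s$ outside $D(\sigma_k,s)$.

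If $z\in D(\sigma_k,s)$, choose $v_0$ in the $k$th satellite. The central copy contributes at most $d$ there. For all other $z$, let $v_0$ be the central copy. In both cases the new contributions total at most $B\lambda$.

*Proof of 3.* In the coordinate in which $E_v$ becomes $E$, write
$$g_{E_v}(z)=\sum_{l\ge1}b_lz^{-l},\qquad|z|>2.$$
By Lemma 4.3, $|b_l|\le5\cdot2^l$. Call $v$ *good* if $|b_l|\le20^{-\Lambda}$ for all $l<q$.

Suppose there is no good index, and put $\alpha=20^{-\Lambda}\rho^{q-1}$. We claim that for the set $X$ of every copy of $\mathcal T_i$ in the construction,
$$\sup\operatorname{Re}g_X\ge i\alpha/8.\tag{6.2}$$
For $i=0$ this holds because $g_X(\infty)=0$. For a copy of $\mathcal T_{i+1}$, work in its own coordinate and write
$$g_X=g_{\rm cen}+g_{\rm walls}+\sum_kg_{X_k},$$
where the $X_k$ are the satellites.

The central copy is not good, so one of the coefficients $b_l\rho^l$, $l<q$, of $g_{\rm cen}$ exceeds $\alpha$ in modulus. The terms with $l\ge q$ contribute at most $C(\rho/s)^q$ at the points $\sigma_k$. Lemma 4.2 therefore gives an index $k$ with
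$$\operatorname{Re}g_{\rm cen}(\sigma_k)\ge\alpha/4-Cs^{-q}\lambda.$$
In $D(\sigma_k,4\lambda)$, Lemma 4.3 and the Schwarz lemma give
$$|g_{\rm cen}-g_{\rm cen}(\sigma_k)|\le\frac{C\lambda}s,\qquad\sum_{k'\ne k}|g_{X_{k'}}|\le\frac{Cn\lambda}s,\qquad|g_{\rm walls}|\le\frac{Cd}{\eta s}.$$
The supremum of $\operatorname{Re}g_{X_k}$ is approached in this disc. Hence
$$\sup\operatorname{Re}g_X\ge\sup\operatorname{Re}g_{X_k}+\alpha/4-B\lambda\ge(i+1)\alpha/8.$$
This proves (6.2). For $i=T$ its right side exceeds $5$, contrary to Lemma 4.3. So a good index $v$ exists.

Now use the coordinate in which $(E_v,u_v)$ is $(E,u)$. The function $g-g_E$ is analytic and bounded by $6$ in $D(0,s/\rho)$. Let $a$ be its value at $0$. In $D(0,4)$ we have
$$|g-g_E-a|\le C\rho/s\le6^{-\Lambda}\le|u|.\tag{6.3}$$

Put $V=\sum_{l<q}b_lz^{-l}$. On $|z|=8$ we have $|V/u|\le20^{-\Lambda}10^\Lambda\le1$. Let $\Pi$ be the sum of the terms with positive powers of $z$ in the expansion of $V/u$ at $\infty$. Cauchy's inequalities give $|\Pi|\le1$ in $D(0,4)$.

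Since $(g_E-V)/u$ is analytic at $\infty$, so is $g_E/u-\Pi$. As $u$ has no finite zeros, this function is analytic in all of $\widehat{\mathbb C}\setminus E$. Its modulus has upper limit at most $10/\eta+1$ at $E$. So $|g_E/u|\le10/\eta+2$ in $D(0,4)$. Together with (6.3), this proves statement 3. $\square$

The constant in statement 3 does not depend on $\Lambda$. This is what allows the lemma to be iterated.

# 7. The Fermat curve and its annular covers

Fix $\theta\in(1/2,1)$, let $N$ be large, and put $\varrho=\theta^N$. Let $Z$ be the sphere with the closed discs of radius $\varrho$ about the roots of $z^N=-1$ removed. Let
$$S=\{(X,Y)\in\mathbb C^2:\ X^N+Y^N=1,\ Y/X\in Z\}.$$
The map $z=Y/X$ makes $S$ an unbranched $N$-sheeted cover of $Z$. We have $\max(|X|,|Y|)^N=\max(1,|z|^N)/|1+z^N|$, so
$$2^{-1/N}\le\max(|X|,|Y|)\le C^{1/N}\theta^{-1}<2\quad\text{on }S.\tag{7.1}$$
Near $o=(1,0)$, the surface contains the disc
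$$\big((1-Y^N)^{1/N},\,Y\big)=\sum_{l\ge0}c_lY^l,\qquad|Y|<1/2,\tag{7.2}$$
where $c_l\in\mathbb C^2$ and $|c_l|\le1$.

Let $\Delta^+$ and $\Delta^-$ be the sets $\{|z|\le1\}$ and $\{1\le|z|\le\infty\}$, with the open discs of radius $\sqrt\varrho$ about the roots removed. Both are closed Jordan domains, so $S$ has $N$ sheets over each. We use hyperbolic metrics of curvature $-1$.

**Lemma 7.1.** *The surface $S$ is connected. Let $\pi:\mathbb D\to S$ be the universal covering, with $\pi(0)=o$. There is $L\le C\log N$ such that every sheet over $\Delta^\pm$ has a lift in the hyperbolic disc $\mathbb B$ of radius $L$ about $0$.*

*Proof.* The hyperbolic density of $Z$ is at most $2/\operatorname{dist}(z,\partial Z)$. Near a root $\omega$, the annulus $\varrho<|z-\omega|<2/N$ gives the further bound
$$\frac2{|z-\omega|}\Big(\min\Big\{\log\frac{|z-\omega|}\varrho,\ \log\frac2{N|z-\omega|}\Big\}\Big)^{-1}.$$
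Join $z\in\Delta^+$ to $0$ along a radius. If $z$ is within $1/N$ of a root $\omega$, first move along the circle about $\omega$ to the radius $[0,\omega]$. This path lies in $\Delta^+$. Its hyperbolic length is at most $C\log N+C\log\log(1/\varrho)\le C\log N$. The same argument in the variable $1/z$ joins points of $\Delta^-$ to $\infty$.

A ray from $0$ to $\infty$ through an $N$th root of unity also has length at most $C\log N$. Two such rays form a loop enclosing any prescribed number of holes. A turn about one hole multiplies $X$ by $e^{-2\pi i/N}$. So all points of $S$ over $0$ and $\infty$ are joined to $o$ by paths of length at most $C\log N$. The lemma follows. $\square$

**Lemma 7.2.** *Let $G$ be analytic in $\mathbb D$, with $|G|\le M$. Suppose that*

- *$|G(\zeta)-G(\zeta')|\le\tau$ whenever $\zeta,\zeta'\in\mathbb B$ and $\pi(\zeta)=\pi(\zeta')$;*
- *$|(X\circ\pi)G-1|\le3/4$ at the zeros of $Y\circ\pi$.*

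*Then $1\le C(\tau+MN\theta^{N/2})$.*

*Proof.* Let $h^\pm$ be the average of $(X\circ\pi)G$ over the $N$ lifted sheets above $\Delta^\pm$. These are analytic functions of $z$, bounded by $2M$. We have $|h^+(0)|\ge1/4$. Also $h^-(\infty)=0$, because $X=0$ over $\infty$. On the common boundary arcs of $\Delta^+$ and $\Delta^-$ we have $|h^+-h^-|\le2\tau$.

Write $h^+(0)$ and $h^-(\infty)$ as integrals against $dz/(2\pi iz)$ over $\partial\Delta^\pm$, and subtract. The remaining boundary arcs have total length $2\pi N\sqrt\varrho$. $\square$

Let $\mathcal G$ consist of the deck transformations $\gamma\ne\mathrm{id}$ which move $0$ by at most $2L$. If necessary, add other nontrivial ones so that $\#\mathcal G\ge2$. By the Schwarz lemma, $|Y\circ\pi(\zeta)|\le2|\zeta|$. So $\pi$ maps $D(0,1/4)$ into the disc (7.2), and is injective there. The orbit of $0$ is thus uniformly separated, and $\#\mathcal G\le Ce^{2L}$. Put
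$$j=\lceil4Ne^L\rceil\le N^C.$$

The surface $S$ is the interior of a compact bordered surface. Hence each $\mathbb D/\langle\gamma\rangle$ is a nondegenerate annulus, marked by the image of $0$. It is symmetric about the diameter through the marked point. Map one half onto a half-plane, sending the marked point to $\infty$, and reflect. This identifies the annulus with $\widehat{\mathbb C}\setminus E_\gamma$, where $E_\gamma$ consists of two collinear segments. We denote the variable there by $\xi$, and the covering by
$$\pi_\gamma=(X_\gamma,Y_\gamma):\widehat{\mathbb C}\setminus E_\gamma\to S,\qquad\pi_\gamma(\infty)=o.$$

The disc (7.2) lifts to a univalent function $\xi_\gamma(Y)$ with a pole at $0$. After a similarity, $E_\gamma$ is parallel to $e^{i\pi/4}$ and $\xi_\gamma(Y)=e^{i\phi}/(4Y)+O(Y)$ for some real $\phi$. The classical bound for the omitted set of a univalent function in the exterior of a disc gives $E_\gamma\subset\overline{\mathbb D}$.

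**Lemma 7.3.** *There is $K=\exp(C^j)$, and for each $\gamma\in\mathcal G$ a block $(E_\gamma,u_\gamma)$ of size at most $K$, such that $|u_\gamma|\ge1/K$ at $E_\gamma$ and*
$$|u_\gamma(\xi_\gamma(Y))-Y|\le(C|Y|)^{j+1},\qquad|Y|\le c.\tag{7.3}$$
*Moreover, there are analytic $\mathbb C^2$-valued functions $w_{\gamma,i}$ on $\widehat{\mathbb C}\setminus E_\gamma$, $-1\le i\le j$, bounded by $K$, with*
$$w_{\gamma,i}=c_{j-i}+u_\gamma w_{\gamma,i-1}\quad(0\le i\le j),\qquad w_{\gamma,j}=\pi_\gamma.$$

*Proof.* We have $|Y_\gamma|\le2$ and $|\xi Y_\gamma|\to1/4$ at $\infty$. By Lemma 4.3, one segment $I$ of $E_\gamma$ has length at least $c$. Let $v$ map $\widehat{\mathbb C}\setminus I$ conformally onto $\mathbb D$, with $v(\infty)=0$. Then $|v|$ is comparable to $1/(1+|\xi|)$.

Hence a branch of $\log(Y_\gamma/v)$ is analytic in $v$ and bounded by $C$ in a disc $|v|<c$. Let $Q$ be its Taylor polynomial of degree $j$. Then $|Q|\le C^j$ in $\mathbb D$, and $u_\gamma=ve^{Q(v)}$ has the stated properties. Put
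$$w_{\gamma,i}=u_\gamma^{\,i-j}\Big(\pi_\gamma-\sum_{l<j-i}c_lu_\gamma^l\Big).$$
By (7.2) and (7.3), these functions are analytic at $\infty$. The maximum principle bounds them by $\exp(C^j)$, with a larger $C$. $\square$

# 8. The main construction

We may assume that $K$ exceeds $e^N$, $j$ and $\#\mathcal G$. Put
$$\eta=K^{-2},\qquad y=\eta^4,\qquad\varepsilon=y^{2j}.$$

**8.1. The set.** Let $n=\#\mathcal G-1$, $s=t^n$ and $\lambda=s\varepsilon^4$. Form a star $(E_0,u_0)$ from one copy of each block $(E_\gamma,u_\gamma)$, with ratio $\lambda$. Here all $\omega_k$ equal $e^{i\pi/4}$, and $d=K\varepsilon^4$. By (5.5), its size is at most $\Lambda_0=\exp(1/\varepsilon)$.

The disc $|\xi|<\varepsilon^{-2}$ about a copy of $E_\gamma$ will be called a *chamber of type $\gamma$*. It contains no other segments. Outside its chamber, $|u_\gamma|\le2K\varepsilon^2$.

Apply Lemma 6.1 repeatedly, always with the same $\eta$ and $\varepsilon$:
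$$(E_{i+1},u_{i+1})=(E_i^+,u_i^+),\qquad0\le i<j.$$
The chambers of $E_{i+1}$ are those of its copies of $E_i$. Statement 1 of the lemma gives, inductively,
$$\begin{gathered}|u_i/u_\gamma-1|\le2(i+1)\varepsilon\ \text{ in chambers of type }\gamma,\\ |u_i|\le8\eta\ \text{ outside the chambers},\qquad|u_i|\ge\eta/2\ \text{ at }E_i.\end{gathered}\tag{8.1}$$
Indeed, the original bounds $4\eta$ and $\eta$ change at most by factors $(1\pm\varepsilon)^{j+1}$. In particular, the lemma applies at every step.

The size bounds satisfy $\Lambda_{i+1}=\exp\exp(C\Lambda_i^4)$. So $\log^*\Lambda_j\le Cj\le N^{C_0}$. We take $E=E_j$.

**8.2. The data.** Define functions $w_i\in H^\infty(\widehat{\mathbb C}\setminus E_i)^2$ by
$$w_0=c_j+\sum_\gamma u_\gamma w_{\gamma,-1},\qquad w_{i+1}=c_{j-i-1}+\sum_v(u_iw_i)_v.$$
Each summand is transplanted to its own copy. In the second sum, $v$ runs over the copies of $E_i$ in $E_{i+1}$. We claim that
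$$\begin{aligned}|w_i-w_{\gamma,i}|&\le K^{2i+5}\varepsilon&&\text{in chambers of type }\gamma,\\|w_i-c_{j-i}|&\le20\eta&&\text{outside the chambers}.\end{aligned}\tag{8.2}$$
For $i=0$ this holds because each summand is at most $2K^2\varepsilon^2$ outside its chamber.

Assume (8.2) for $i$. Then $|w_i|\le2K$ everywhere, and $|w_i|\le2$ outside the chambers. By statement 2 of Lemma 6.1, all summands of $w_{i+1}$ but one contribute at most $2K\varepsilon$ in total.

Outside the chambers, the remaining summand is at most $16\eta$. In a chamber of type $\gamma$, it differs from $u_\gamma w_{\gamma,i}$ by at most
$$2K\cdot K^{2i+5}\varepsilon+2(i+1)K^2\varepsilon,$$
by (8.1). This proves (8.2) for $i+1$.

Put $F=w_j$. Then $F(\infty)=c_0=(1,0)$, and
$$|F-\pi_\gamma|\le\eta\ \text{ in chambers of type }\gamma,\qquad|F-(1,0)|\le20\eta\ \text{ elsewhere}.\tag{8.3}$$
With (7.1), this proves statement 1 of Theorem 3.1.

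# 9. The lower bound for solutions

Suppose that $g=(g_1,g_2)$ is analytic in $D(0,4)\setminus E$, with $|F\cdot g-1|\le1/2$ and $|g|\le M:=\theta^{-N/3}$. We derive a contradiction for large $N$.

**9.1. A common jet.** Let $A=C/\eta$ be the constant in statement 3 of Lemma 6.1. Apply that statement to $\varphi_0=g_1/M$. In the frame of some copy of $E_{j-1}$, whose function we call $u^{(1)}$, we get
$$\varphi_0=a_0+u^{(1)}\varphi_1,\qquad|\varphi_1|\le A.$$
Apply the statement again to $\varphi_1/A$ in that frame, and continue. After $j$ steps we reach a copy of $E_0$, in whose frame
$$\varphi_0=\sum_{l<j}a_l\,u^{(1)}\cdots u^{(l)}+u^{(1)}\cdots u^{(j)}\varphi_j,\qquad|a_l|\le6A^l,\quad|\varphi_j|\le A^j.$$

This copy has one chamber of each type, and the numbers $a_l$ are the same for all of them. In the chamber of type $\gamma$, consider the points $\xi=\xi_\gamma(Y)$ with $|Y|=y$. They satisfy $|\xi|\le1/y$. By (7.3) and (8.1), each $u^{(l)}$ differs there from $Y$ by at most $(Cy)^{j+1}$. Hence at these points
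$$\Big|\varphi_0-\sum_{l<j}a_lY^l\Big|\le(CAy)^j\le y^{j/2}.\tag{9.1}$$

**9.2. Descent to the Fermat curve.** In the chamber of type $\gamma$, the difference $g-g_{E_\gamma}$ is analytic and bounded by $6M$. Replace it by its value at $\xi=0$. This gives an analytic function $g^\gamma$ on $\widehat{\mathbb C}\setminus E_\gamma$ with $|g^\gamma|\le11M$ and
$$|g-g^\gamma|\le CM\varepsilon^2|\xi|\quad\text{in the chamber}.\tag{9.2}$$
By (8.3) and (9.2), near $E_\gamma$ we have
$$|\pi_\gamma\cdot g^\gamma-1|\le1/2+CM\eta\le3/4.\tag{9.3}$$
By the maximum principle, (9.3) holds in all of $\widehat{\mathbb C}\setminus E_\gamma$.

Let $G_\gamma$ be the lift to $\mathbb D$ of the first component of $g^\gamma$. Then $G_\gamma\circ\gamma=G_\gamma$. By (9.1) and (9.2), for $\gamma,\gamma'\in\mathcal G$,
$$\big|g_1^\gamma(\xi_\gamma(Y))-g_1^{\gamma'}(\xi_{\gamma'}(Y))\big|\le CMy^{j/2}$$
on $|Y|=y$, and hence for $|Y|\le y$. Since $|Y\circ\pi(\zeta)|\le2|\zeta|$, we get $|G_\gamma-G_{\gamma'}|\le CMy^{j/2}$ for $|\zeta|\le y/2$. Hadamard's three circles theorem now gives
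$$|G_\gamma(\zeta)-G_{\gamma'}(\zeta)|\le CM|\zeta|^{j/4},\qquad y/2\le|\zeta|<1.$$
On $\mathbb B$ we have $|\zeta|\le1-e^{-L}$. So, by the choice of $j$,
$$|G_\gamma-G_{\gamma'}|\le CMe^{-N}\quad\text{on }\mathbb B.\tag{9.4}$$

Let $G$ be any one of the functions $G_\gamma$. Distinct points of $\mathbb B$ with the same image in $S$ differ by an element $\gamma\in\mathcal G$, and $G_\gamma$ takes equal values at them. Thus (9.4) gives the first hypothesis of Lemma 7.2, with $\tau=CMe^{-N}$. The second hypothesis follows from (9.3). The lemma yields
$$1\le C\,\theta^{-N/3}\big(e^{-N}+N\theta^{N/2}\big),$$
which is false for large $N$. This proves Theorem 3.1, and with it Theorems 2.1 and 2.2. $\square$

## References

[1] D. E. Barrett and J. Diller, *A new construction of Riemann surfaces with corona*, J. Geom. Anal., **8** (1998), 341–347.

[2] M. Behrens, *The corona conjecture for a class of infinitely connected domains*, Bull. Amer. Math. Soc., **76** (1970), 387–391.

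[3] L. Carleson, *Interpolations by bounded analytic functions and the corona problem*, Ann. of Math., **76** (1962), 547–559.

[4] L. Carleson, *On $H^\infty$ in multiply connected domains*, Conference on harmonic analysis in honor of Antoni Zygmund, Vol. II, Wadsworth, 1983, 349–372.

[5] J. M. Enríquez-Salamanca and M. J. González, *A new approach to the corona theorem for domains bounded by a $C^{1+\alpha}$ curve*, Ann. Acad. Sci. Fenn. Math., **40** (2015), 767–772.

[6] T. W. Gamelin, *Localization of the corona problem*, Pacific J. Math., **34** (1970), 73–81.

[7] T. W. Gamelin, *Uniform algebras and Jensen measures*, Cambridge University Press, 1978.

[8] J. B. Garnett and P. W. Jones, *The corona theorem for Denjoy domains*, Acta Math., **155** (1985), 27–40.

[9] J. Handy, *The corona theorem on the complements of certain square Cantor sets*, arXiv:0712.1039.

[10] P. W. Jones and D. E. Marshall, *Critical points of Green's function, harmonic measure, and the corona problem*, Ark. Mat., **23** (1985), 281–314.

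[11] C. N. Moore, *The corona theorem for domains whose boundary lies in a smooth curve*, Proc. Amer. Math. Soc., **100** (1987), 266–270.

[12] M. Nakai, *Corona problem for Riemann surfaces of Parreau–Widom type*, Pacific J. Math., **103** (1982), 103–109.

[13] B. M. NewDelman, *Homogeneous subsets of a Lipschitz graph and the corona theorem*, Publ. Mat., **55** (2011), 93–121.

[14] W. Pan, Z. Wang and J. Yu, *Two-generator corona counterexamples on products of domains with $C^2$ boundary*, arXiv:2612.51175.

[15] H. Widom, *$H_p$ sections of vector bundles over Riemann surfaces*, Ann. of Math., **94** (1971), 304–324.
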